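\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator*{\Res}{Res}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{hyp}{Hypothesis M}

\begin{document}
\title{On the lower order terms in Manin's conjecture for del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper contains a formula for the whole polynomial in the strong form of Manin's conjecture for surfaces, including its constant term. The polynomial is a combination of Euler products, plus one constant for each conic bundle, obtained by regularising the sum of the Peyre constants of the fibres. The formula is proved for the split quintic del Pezzo surface and for equivariant compactifications of $\Ga^2$. For split cubic and quartic surfaces it is deduced from a hypothesis that concerns only the continuation of the height zeta function and the position of its poles.
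\end{abstract}

\section{Introduction}

Let $X$ be a del Pezzo surface over $\Q$, or the minimal desingularisation of a singular one. Let $H$ be an anticanonical height, let $U\subset X$ be the complement of the negative curves, and put
$$
N_{U,H}(B)=\#\{x\in U(\Q):H(x)\le B\},\qquad Z_{U,H}(s)=\sum_{x\in U(\Q)}H(x)^{-s}.
$$
When the degree is at least three, the strong form of Manin's conjecture \cite{fmt} predicts that
\begin{equation}\label{manin}
N_{U,H}(B)=BP(\log B)+O(B^{1-\delta})
\end{equation}
for some $\delta>0$. The polynomial is then
\begin{equation}\label{defP}
P(\ell)=\Res_{s=1}\frac{Z_{U,H}(s)e^{(s-1)\ell}}{s}.
\end{equation}
Its degree should be $\rho-1$, where $\rho$ is the rank of $\Pic X$, and Peyre \cite{p} has predicted its leading coefficient.

Our concern is with the other coefficients. Swinnerton-Dyer \cite{swd} proposed a refinement of the shape \eqref{manin} for cubic surfaces. De la Bret\`eche and Browning \cite{bb} proved \eqref{manin} for the singular quartic surface
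\begin{equation}\label{D5}
x_0x_1-x_2^2=x_0x_4-x_1x_2+x_3^2=0,
\end{equation}
and asked for a version of the conjecture that would interpret the lower order coefficients. Their constant term involves a quantity $12/\pi^2+2\beta$, in which $\beta$ is assembled from fractional parts.

Formulae of the shape \eqref{manin} are known for toric varieties \cite{bt,ct0} and for equivariant compactifications of vector groups \cite{ct}. For the split quintic surface the leading term is due to de la Bret\`eche \cite{b}, and Bernert, Derenthal and Wilsch \cite{bdw} have obtained it for arbitrary anticanonical heights. It is not known for any non-singular cubic surface. We do not change this: in degrees three and four our result is conditional.

Suppose first that $X$ is non-singular and split, of degree $3$, $4$, $5$ or $6$. Write $A=-K_X$. Choose smooth adelic metrics on a basis of $\Pic X$. They define heights $H_D$ for all $D\in\Pic X\otimes\C$, multiplicative in $D$, and we take $H=H_A$. Put
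$$
Z(D)=\sum_{x\in U(\Q)}H(x)^{-1}H_D(x)^{-1},
$$
so that $Z_{U,H}(1+z)=Z(zA)$. Let $\cH$ be the set of pull-backs of a line under birational morphisms $X\to\PP^2$, and let $\cF$ be the set of classes of conics. The elements of $\cB=\cH\cup\cF$ span the extremal rays of the nef cone. Hence the effective cone $\Lambda$ is cut out by the inequalities $D.b\ge0$ for $b\in\cB$.

\begin{hyp}
The series $Z(D)$ converges absolutely when $\Re D$ is in the interior of $\Lambda$. The function $G(D)=Z(D)\prod_{b\in\cB}(D.b)$ extends holomorphically to a neighbourhood of $0$. It vanishes on $F^\perp\cap F'^\perp$ whenever $F,F'\in\cF$ and $F.F'\ge2$.
\end{hyp}

This asks that the singularities of $Z$ at the origin be of the same kind as those of the Laplace transform of the nef cone. The last condition concerns non-adjacent facets of $\Lambda$, and it is empty in degrees five and six. No value is prescribed for any leading constant.

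Let $\omega_v$ be the local Tamagawa measure on $X(\Q_v)$, and let $s_L$ be the canonical section attached to a line $L$. For a set $S$ of disjoint lines we write $u_L=-D.L$ and define
\begin{equation}\label{T}
T_S(D)=I_\infty\prod_p\Big(1-\frac1p\Big)^{\rho-\#S}I_p,\qquad
I_v=\int_{X(\Q_v)}\prod_{L\in S}\|s_L\|_v^{u_L}\dd\omega_v .
\end{equation}
This continues meromorphically to $D=0$. For $h\in\cH$ let $S(h)$ be the set of lines orthogonal to $h$. For $F\in\cF$ and $b\in\cB$ with $F.b=1$, let $S(F,b)$ be the set of lines orthogonal to both. Put
$$
z_b=-\frac{D.b}{A.b},\qquad D_b=D+z_bA,\qquad w(z)=\frac{e^{z\ell}}{1+z},
$$
and
\begin{equation}\label{M}
M(\ell;D)=\sum_{h\in\cH}\frac{w(z_h)}{3}T_{S(h)}(D_h)
+\sum_{F\in\cF}\frac{w(z_F)}2\sum_{\substack{b\in\cB\\ F.b=1}}\frac{T_{S(F,b)}(D_F)}{D_F.b}.
\end{equation}
There is one term for each contraction of $X$ to $\PP^2$ or to a ruled surface, making $72+864$ terms for a cubic surface. Every term is singular at $D=0$. We shall see unconditionally in \S\ref{agree} that their sum is not.

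The second ingredient is global. For $F\in\cF$ define
\begin{equation}\label{Y}
Y_F(\tau)=\sum_{C}c(C;\tau),\qquad
c(C;\tau)=\lim_{B\to\infty}\frac1B\sum_{\substack{x\in C(\Q)\\H(x)\le B}}H_F(x)^{-\tau},
\end{equation}
where $C$ runs over the non-singular conics of class $F$ defined over $\Q$. The limit exists by equidistribution on $C\cong\PP^1$, and $c(C;0)$ is the Peyre constant of $C$. We can now state our main result.

\begin{thm}\label{main}
Assume Hypothesis M. Then each $Y_F(\tau)$ converges for $\tau>0$ and extends meromorphically to $\tau=0$. Let $\gamma_F$ be the constant term of its Laurent series there. Then the polynomial \eqref{defP} is
\begin{equation}\label{formula}
P(\ell)=M(\ell;0)+\sum_{F\in\cF}\gamma_F .
\end{equation}
It has degree $\rho-1$, and its leading coefficient is Peyre's constant.
\end{thm}

Thus the continuation of $Z$ already forces Peyre's constant, along with every other coefficient. We propose \eqref{manin} and \eqref{formula} as a complete form of Manin's conjecture for split cubic and quartic surfaces. In degree five it can be proved.

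\begin{thm}\label{quintic}
Let $X$ be the split quintic del Pezzo surface. Take the metrics defined by its smooth model over $\Z$ at the finite places, and any smooth metrics at the real place. Then Hypothesis M is true, and \eqref{manin} holds with $P$ given by \eqref{formula}.
\end{thm}

The same division into a local part and a sum over conics holds for every smooth projective equivariant compactification $X$ of $U=\Ga^2$ over $\Q$ with strict normal crossings boundary. Here $X$ need be neither split nor del Pezzo. Write $H=\prod_vH_v$, with $H_v=\|\partial_1\wedge\partial_2\|_v^{-1}$. We take the metric to be smooth at the finite places, but only Lipschitz at the real place, so that the maximum norm is allowed. Put
$$
V(s)=\int_{\A^2}H(x)^{-s}\dd x,
$$
where $\A$ is the ring of adeles.

Call a non-zero rational linear form $t$ on $U$ \emph{special} if there is a boundary component along which it has no pole. Up to scalars there are finitely many special forms, and each defines a conic bundle. Complete $t$ to coordinates $(t,y)$, and for $t\in\A$ let
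$$
c(t)=\frac12\int_\R\frac{\dd y}{H_\infty(t_\infty,y)}\prod_p\Big(1-\frac1p\Big)\int_{\Q_p}\frac{\dd y}{H_p(t_p,y)},\qquad
\langle t\rangle=\prod_v\max\{1,|t_v|_v\}.
$$
For $t\in\Q$, the number $c(t)$ is the Peyre constant of the corresponding conic.

\begin{thm}\label{additive}
For each special form the limit
\begin{equation}\label{gamma}
\gamma=\lim_{\tau\to0+}\Big(\sum_{t\in\Q}\frac{c(t)}{\langle t\rangle^{\tau}}-\int_{\A}\frac{c(t)}{\langle t\rangle^{\tau}}\dd t\Big)
\end{equation}
exists. Moreover \eqref{manin} holds with
$$
P(\ell)=\Res_{s=1}\frac{V(s)e^{(s-1)\ell}}s+\sum\gamma,
$$
where the sum is over the special forms up to scalars. For the surface \eqref{D5} there is one such form, and the constant $12/\pi^2+2\beta$ of \cite[Theorem 1]{bb} equals $\gamma$.
\end{thm}

The constant of de la Bret\`eche and Browning is therefore an analogue of Euler's constant for the pencil of conics. The summand $12/\pi^2$ is the term $t=0$ in \eqref{gamma}.

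Height zeta functions in several variables, and their residues along faces of the effective cone, are taken from Batyrev and Tschinkel \cite{bt}. Separating poles by a shift which then tends to zero is a familiar device in the theory of moments of $L$-functions \cite{cfkrs}. For Theorem \ref{quintic} we integrate a product of five Eisenstein series, treating the cusp in the manner of Zagier \cite{z}. Theorem \ref{additive} rests on the Fourier estimates of Chambert-Loir and Tschinkel \cite{ct}.

\section{Agreement with Peyre's constant}\label{agree}

Hypothesis M is not assumed in this section. For almost all $p$, integration over residue classes in \eqref{T} gives
$$
I_p=1+\frac{\rho-\#S}{p}+\frac{1-\#S}{p^2}+\Big(1-\frac1{p^2}\Big)\sum_{L\in S}\frac1{p^{1+u_L}-1}.
$$
The remaining $I_v$ are holomorphic for $\Re u_L>-1$. Hence $T_S$ is the product of $\prod_{L\in S}\zeta(1+u_L)$ and an Euler product that converges absolutely for $\Re u_L>-1/2$. It follows that
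\begin{equation}\label{drop}
(u_LT_S)\big|_{u_L=0}=T_{S\setminus\{L\}},\qquad T_\emptyset=\tau_H(X),
\end{equation}
where $\tau_H(X)$ is the Tamagawa number.

The conic bundle attached to $F\in\cF$ has $\rho-2$ singular fibres, each a pair of lines. Contracting one line from each pair gives $\PP^1\times\PP^1$ or the blow-up of $\PP^2$ in a point. The nef cone of this surface is spanned by $F$ and a class $b\in\cB$ with $F.b=1$. In this way the $2^{\rho-2}$ choices of lines are precisely the sets $S(F,b)$. Together with $F$, each of them is a basis of $F^\perp$.

\begin{lem}\label{hol}
The function $M(\ell;D)$ is holomorphic at $D=0$. Its value $M(\ell;0)$ is a polynomial of degree $\rho-1$, whose leading coefficient is Peyre's constant.
\end{lem}

\begin{proof}
Each term of \eqref{M} is a holomorphic function divided by a product of $\rho-1$ independent linear forms. We show that the resulting simple poles cancel in pairs.

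Consider the pole of the term $(F,b)$ along $D_F.L=0$, where $L\in S=S(F,b)$. Replacing $L$ by $L'=F-L$ gives a set $S(F,b')$, and $D_F.L'=-D_F.L$. On the polar hyperplane, $D_F$ lies in the span of $F$ and $S\setminus\{L\}$, so that $D_F.b=D_F.b'$. By \eqref{drop} this pole cancels against the corresponding pole of the term $(F,b')$.

The other pole of the term $(F,b)$ comes from $D_F.b=(A.b)(z_F-z_b)$. Its polar part is
\begin{equation}\label{edge}
\frac{w(z_F)T_{S(F,b)}(D_F)}{(A.F)(A.b)(z_F-z_b)},
\end{equation}
and $D_F=D_b$ on the polar hyperplane. If $b\in\cF$, then the term $(b,F)$ has the opposite polar part. If $b=h\in\cH$, then $L=h-F$ belongs to $S(h)$ and $-D_h.L=2(z_h-z_F)$. By \eqref{drop} the term $h$ then has polar part opposite to \eqref{edge}. All poles have now been paired, and so $M$ is holomorphic.

Replace $D$ by $\ve D$, with $D$ generic, and extract the coefficient of $\ve^0$. This shows that $M(\ell;0)$ is a polynomial of degree at most $\rho-1$, in which $\ell^{\rho-1}$ has coefficient
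\begin{equation}\label{top}
\frac{\tau_H(X)}{(\rho-1)!}\sum_{b\in\cB}\frac{z_b^{\rho-1}\mathcal X_b(D_b)}{A.b}.
\end{equation}
Here
$$
\mathcal X_h(D)=\prod_{L\in S(h)}\frac1{u_L},\qquad
\mathcal X_F(D)=\sum_{F.b=1}\frac1{D.b}\prod_{L\in S(F,b)}\frac1{u_L}.
$$

Let $\mathcal X(D)=\int e^{-D.y}\dd y$, the integral being over the nef cone. This is a rational function, homogeneous of degree $-\rho$. Its poles are simple and lie along the hyperplanes $b^\perp$. The residue along $b^\perp$ is the corresponding integral over the image of the cone modulo $b$. For $b=h$ this image is the orthant dual to $S(h)$, and the residue is $\mathcal X_h$. For $b=F$ we take residues once more and expand in partial fractions in the direction of $F$, which gives $\mathcal X_F$.

The sum in \eqref{top} is therefore the sum of the residues of $z^{\rho-1}\mathcal X(D+zA)$. On expanding at $z=\infty$ we see that it equals $\mathcal X(A)$. Since $X$ is split, $\mathcal X(A)\tau_H(X)/(\rho-1)!$ is Peyre's constant.
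\end{proof}

\section{Preliminary limits}\label{limits}

In this section and the next we assume Hypothesis M. We first evaluate $Z$ near certain faces of $\Lambda$. The hypothesis is needed only to discard tails.

\begin{lem}\label{face}
Let $X\to Y$ contract a set $S$ of disjoint lines, where $Y$ is $\PP^2$ or $\PP^1\times\PP^1$. Let $r=\rho-\#S$, and let $N$ be the pull-back of $\mathcal O(1)$ or $\mathcal O(1,1)$ respectively. If $D=\sum_{L\in S}u_LL$, with all $u_L>0$ sufficiently small, then
$$
\lim_{\sigma\to0+}\sigma^rZ(D+\sigma N)=T_S(D).
$$
\end{lem}

\begin{proof}
We have $A=\kappa N-\sum_{L\in S}L$, with $\kappa=3$ or $2$ respectively. Let $H_Y$ be the standard height on $Y$ for this line bundle, and put $g=H_N/H_Y$. Then $g$ is a positive continuous function on $X(\A)$ that depends on finitely many places. The summand of $Z(D+\sigma N)$ is $fg^{-\sigma}H_Y^{-\kappa-\sigma}$, where
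$$
f=g^{-\kappa}\prod_{L\in S}\prod_v\|s_L\|_v^{u_L-1}.
$$
The factor $g^{-\sigma}$ tends uniformly to $1$ and may be ignored.

Let $\omega_Y$ be the Tamagawa measure on $Y(\A)$, with convergence factors $(1-1/p)^r$. Up to constants whose product is $1$, the measure $\omega_v$ has density $g_v^{-\kappa}\prod_L\|s_L\|_v^{-1}$ with respect to the local measure on $Y$. Hence $\int f\dd\omega_Y=T_S(D)$. Equidistribution on projective spaces \cite{p} gives
\begin{equation}\label{equi}
\lim_{\sigma\to0+}\sigma^r\sum_{x\in U(\Q)}\phi(x)H_Y(x)^{-\kappa-\sigma}=\int\phi\dd\omega_Y
\end{equation}
for every continuous function $\phi$ on $Y(\A)$.

Put $\Pi=\prod_{L\in S}\prod_v\|s_L\|_v^{-1}$. Let $\psi$ be a continuous non-increasing function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We claim that \eqref{equi} also holds for $\phi=f\psi(\Pi/R)$, for each fixed $R$.

Omit from $f$ and $\Pi$ the factors at primes $p>R'$, where $R'$ is large. The resulting function $\phi'$ vanishes whenever one of the remaining components is close to a blown-up point, and so it is continuous on $Y(\A)$. Both $\phi$ and $\phi'$ are $O_R(1)$. They agree unless $x$ is congruent to a blown-up point modulo some $p>R'$.

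The number of rational points of height at most $T$ in $\PP^n$ that are congruent modulo $p$ to a fixed point, without being equal to it, is $O(T^{n+1}/p^n)$. We apply this to $\PP^2$, or to both factors of $\PP^1\times\PP^1$. The latter is permissible because $U$ avoids both rulings through each blown-up point. Thus $\phi-\phi'$ contributes $O_R(\sum_{p>R'}p^{-2})$ to either side of \eqref{equi}, and the claim follows.

Finally take $0<\eta<\min u_L$ and put $D'=D-\eta\sum_{L\in S}L$. The points with $\Pi>R$ contribute at most
$$
R^{-\eta}\sigma^rZ(D'+\sigma N)
$$
to $\sigma^rZ(D+\sigma N)$. Exactly $r$ elements of $\cB$ are orthogonal to $D'$. Hence Hypothesis M shows that this is $O(R^{-\eta})$, uniformly as $\sigma\to0+$. Letting $R\to\infty$ completes the proof.
\end{proof}

\begin{lem}\label{conic}
The series $Y_F(\tau)$ converges for $\tau>0$. For small $\tau>0$ we have
$$
\lim_{\sigma\to0+}\sigma Z(\tau F+\sigma A)=Y_F(\tau).
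$$
\end{lem}

\begin{proof}
Each point of $U(\Q)$ lies on exactly one of the conics $C$ in \eqref{Y}, and $C\setminus U$ is finite. By partial summation the contribution of $C$ to $\sigma Z(\tau F+\sigma A)$ tends to $c(C;\tau)$.

The height $H_F$ is comparable to a height on the base of the pencil. Hence, for any $R$, we have $H_F>R$ on all but finitely many of the conics. The points with $H_F>R$ contribute at most $R^{-\tau/2}\sigma Z(\tau F/2+\sigma A)$. This is $O(R^{-\tau/2})$, since $F.b>0$ for all $b\ne F$. The limit formula follows, together with convergence for small $\tau$. Convergence for all $\tau>0$ is then clear, as $H_F\gg1$.
\end{proof}

\section{The residue calculation}

In this section we prove Theorem \ref{main}. For $b\in\cB$ let $r_b$ be the restriction of $(D.b)Z(D)$ to $b^\perp$, viewed as a meromorphic germ at $0$. Lemma \ref{face} and the identity theorem give
\begin{equation}\label{rh}
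r_h=T_{S(h)}\qquad(h\in\cH).
\end{equation}

Now fix $F\in\cF$. No three extremal rays of the nef cone are coplanar. Hence the forms $D.b$ with $b\ne F$ are pairwise non-proportional on $F^\perp$, and $r_F$ has at most a simple pole along each of them. The residue along $D.b=0$ is the restriction of $(D.F)(D.b)Z(D)$ to $F^\perp\cap b^\perp$. We claim that it equals $T_{S(F,b)}$ if $F.b=1$, and that it vanishes otherwise.

If $b\in\cF$ and $F.b=1$, this is Lemma \ref{face} for $\PP^1\times\PP^1$. If $b\in\cF$ and $F.b\ge2$, it is the last part of Hypothesis M. If $b=h\in\cH$, we can compute the residue from \eqref{rh}. On $h^\perp$ the poles of $T_{S(h)}$ lie along the zeros of the forms $u_L=D.(h-L)$, for $L\in S(h)$. The classes $h-L$ are exactly the $F\in\cF$ with $F.h=1$. The claim therefore follows from \eqref{drop}.

For a small fixed $\eta>0$, and for $D\in F^\perp$ close to $0$, define
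$$
R_F(D)=\frac1{2\pi i}\oint_{|\tau|=\eta}r_F(D+\tau F)\frac{\dd\tau}\tau .
$$
This is holomorphic at $D=0$. For generic $D$ the integrand has simple poles at $\tau=0$ and at the points $\tau=-D.b$ with $F.b=1$. The function $T_{S(F,b)}$ is unchanged when a multiple of $F$ is added to its argument. We deduce that
\begin{equation}\label{rF}
r_F(D)=\sum_{F.b=1}\frac{T_{S(F,b)}(D)}{D.b}+R_F(D).
\end{equation}
Since $A.F=2$, Lemma \ref{conic} says that $r_F(\tau F)=2Y_F(\tau)$. Thus $Y_F$ is meromorphic at $0$, and $R_F(0)=2\gamma_F$.

Finally \eqref{defP} may be written as
$$
P(\ell)=\frac1{2\pi i}\oint_{|z|=\eta}Z(zA)w(z)\dd z
=\lim_{D\to0}\frac1{2\pi i}\oint_{|z|=\eta}Z(D+zA)w(z)\dd z.
$$
For small generic $D$, the poles inside the circle are simple and lie at the points $z_b$. Therefore
$$
P(\ell)=\lim_{D\to0}\sum_{b\in\cB}\frac{w(z_b)}{A.b}\,r_b(D_b).
$$
Inserting \eqref{rh} and \eqref{rF} gives \eqref{formula}. In view of Lemma \ref{hol}, this establishes Theorem \ref{main}.

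\section{The quintic surface}

In this section we prove Theorem \ref{quintic}. We regard $X$ as the quotient by $\mathrm{PGL}_2$ of the set of stable points in $(\PP^1)^5$. Here \emph{stable} means that no three coordinates coincide. The line $L_{ij}$ is the locus where the $i$th and $j$th coordinates agree.

A class $D$ is determined by the multidegree $(m_1,\dots,m_5)$ of its pull-back, and $A$ has multidegree $(2,\dots,2)$. The ten elements $F_i,h_i$ of $\cB$ satisfy
$$
D.F_i=m_i,\qquad D.h_i=\frac12\Big(\sum_{j\ne i}m_j-m_i\Big).
$$
We put $s_i=2+m_i$ and $\eta=1/50$.

We have $N_{U,H}(B)\ll_\ve B^{1+\ve}$ by \cite{b}. The cone $\Lambda$ is generated by the lines, and $H_L\gg1$ on $U(\Q)$. Hence $Z(D)$ converges absolutely when $\Re D$ is in the interior $\Lambda^\circ$.

\subsection{Passage to an integral}

We represent points of $\PP^1(\Q)$ by primitive vectors in $\Z^2$, up to sign. Each $x\in U(\Q)$ is represented by a tuple $\mathbf v=(v_1,\dots,v_5)$ of distinct points which is stable modulo every prime, and this tuple is unique up to $\mathrm{GL}_2(\Z)$. This is the parametrisation by the universal torsor used in \cite{b}, the torsor coordinates being $z_{ij}=\det(v_i,v_j)$.

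By our choice of finite metrics, $H_{L_{ij}}(x)=|z_{ij}|/\|s_{L_{ij}}(x)\|_\infty$. It follows that
$$
H(x)H_D(x)=\mathsf H(\mathbf v;\mathbf s).
$$
Here $\mathsf H$ is smooth and non-zero on the stable tuples in $(\R^2\setminus0)^5$, and is invariant under $\mathsf G=\mathrm{SL}_2(\R)$. It is even and homogeneous of degree $s_i$ in $v_i$.

The group $\mathsf G$ acts properly on the stable locus in $\PP^1(\R)^5$, with compact quotient. Hence there is a smooth function $\chi\ge0$, compactly supported in this locus, such that $\int_{\mathsf G}\chi(g\mathbf v)\dd g=1$ for all stable $\mathbf v$. Put $\phi=\chi/\mathsf H$. Extended by zero, this is smooth on all of $(\R^2\setminus0)^5$.

For square-free $q$, let $\mathcal V_q$ be the set of tuples of five distinct points of $\PP^1(\Q)$ that are unstable modulo every $p\mid q$. With $\Gamma=\mathrm{SL}_2(\Z)$, define
$$
Z_q(D)=\int_{\mathsf G/\Gamma}\sum_{\mathbf v\in\mathcal V_q}\phi(g\mathbf v;\mathbf s)\dd g.
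$$
On unfolding, this becomes a fixed positive multiple of $\sum_{\Gamma\backslash\mathcal V_q}\mathsf H(\mathbf v;\mathbf s)^{-1}$. M\"obius inversion therefore gives
\begin{equation}\label{mob}
Z(D)=c_0\sum_q\mu(q)Z_q(D)
\end{equation}
for a constant $c_0>0$. The absolute convergence required here is supplied by the proof of the next result.

\begin{lem}\label{decay}
The sum $\sum_q\mu^2(q)q^{1/2}|Z_q(D)|$ is bounded when $\Re D$ lies in a compact subset of $\Lambda^\circ$ and all $|\Re m_i|\le\eta$.
\end{lem}

\begin{proof}
We may assume that $D$ is real. Fix $x\in U(\Q)$, with its tuple $\mathbf v$. Every other $\mathrm{GL}_2(\Z)$-orbit of tuples above $x$ arises by expressing the five points in a basis of a lattice $\Z e+n\Z^2$, where $e\in\PP^1(\Z/n\Z)$. The new tuple is still stable modulo the primes not dividing $n$.

For $p^k\,\|\,n$ put $a_i=\min\{k,\mathrm{ord}_p\det(v_i,e)\}$. The vector $v_i$ has to be multiplied by $\prod_pp^{k-a_i}$ to become primitive in the new lattice, and determinants are divided by $n$. Hence $\mathsf H^{-1}$ is multiplied by
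$$
\prod_{p^k\|n}p^{-\sum_is_i(k/2-a_i)}\le\prod_{p^k\|n}p^{-4.95k+2\sum_ia_i}.
$$
Let $W_p$ be the sum of the last local factor over $k\ge1$ and $e\in\PP^1(\Z/p^k\Z)$. There are $O(p^{k-a})$ values of $e$ with $\max a_i=a$. By stability at most two of the $a_i$ are positive, and at most one is positive if $p\nmid\prod z_{ij}$. Thus $W_p\ll p^{-0.95}$ for all $p$, and $W_p\ll p^{-2.95}$ for $p\nmid\prod z_{ij}$.

Since $\prod|z_{ij}|\ll H(x)^2$, the sum in the lemma is
$$
\ll\sum_{x\in U(\Q)}\frac{\prod_p(1+2p^{1/2}W_p)}{H(x)H_D(x)}\ll_\ve Z(D-\ve A).
$$
This is bounded if $\ve$ is small enough.
\end{proof}

\subsection{Analytic continuation}

\begin{lem}\label{cont}
The function $G_q(D)=Z_q(D)\prod_{b\in\cB}(D.b)$ extends holomorphically to the tube $|\Re m_i|<\eta$. There it is $O(q^C(1+|\mathbf s|)^C)$, for a constant $C$.
\end{lem}

\begin{proof}
Identify $\R^2$ with $\C$, and let $f_{k,s}(re^{i\theta})=r^{-s}e^{2ik\theta}$. We have a Fourier expansion
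$$
\phi(\mathbf v;\mathbf s)=\sum_{\mathbf k\in\Z^5}c_{\mathbf k}(\mathbf s)\prod_if_{k_i,s_i}(v_i).
$$
The coefficients are entire, and in the tube they are $O_N((1+|\mathbf s|)^N(1+|\mathbf k|)^{-N})$ for every $N$. The congruence conditions defining $\mathcal V_q$ select at most $q^{10}$ classes $(\xi_i)\in\PP^1(\Z/q\Z)^5$. It is therefore enough to treat one $\mathbf k$ and one class, with bounds that are polynomial in $q$, $|\mathbf k|$ and $|\mathbf s|$. We suppress such polynomial factors for the rest of the proof.

In the usual fundamental domain for $\mathsf G/\Gamma$ we have
$$
g(m,n)=e^{i\theta}y^{-1/2}(m+nx+iny),\qquad |x|\le\tfrac12,\quad x^2+y^2\ge1,
$$
and the measure is a multiple of $y^{-2}\dd\theta\dd x\dd y$. Let $E(g;\xi,k,s)$ be the sum of $f_{k,s}(gv)$ over the points $v\in\PP^1(\Q)$ that reduce to $\xi$, with $v=(1,0)$ omitted. We claim that $E$ continues to $3/2<\Re s<11$, and that
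\begin{equation}\label{eis}
E(g;\xi,k,s)=e^{2ik\theta}\frac{a(s)}{s-2}\,y^{1-s/2}+O(y^{-2}),
\end{equation}
where $a(s)\ll1$, and both $a(s)$ and the error term are holomorphic.

To see this, remove the primitivity condition by M\"obius inversion. This introduces an absolutely convergent sum with coefficients $\mu(d)d^{-s}$. We are left with at most $q^2$ sums, each over the pairs $(m,n)\equiv(m_0,n_0)\bmod q$ with $n\ge1$. Put $\Phi(t)=f_{k,s}(t+i)$, so that
$$
f_{k,s}(g(m,n))=e^{2ik\theta}y^{-s/2}n^{-s}\Phi\Big(\frac{m+nx}{ny}\Big).
$$
Poisson summation and three integrations by parts yield
$$
\sum_{m\equiv m_0\bmod q}\Phi\Big(\frac{m+nx}{ny}\Big)=\frac{ny}q\int_\R\Phi+O\Big(\frac{q^2}{n^2y^2}\int_\R|\Phi'''|\Big).
$$
The error terms are absolutely summable over $n$. The main terms produce the Hurwitz zeta function $\sum_{n\equiv n_0}n^{1-s}$, whose only pole is at $s=2$. This proves \eqref{eis}.

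In a tuple of distinct points at most one $v_i$ equals $(1,0)$. If there is one, it contributes $e^{2ik_i\theta}y^{s_i/2}$. We detect the distinctness of the remaining points by inclusion and exclusion over partitions of their indices. A block $J$ contributes
$$
E\Big(g;\xi,\sum_{j\in J}k_j,\sum_{j\in J}s_j\Big)
$$
if $\xi_j=\xi$ for all $j\in J$, and contributes zero if these classes differ. For $\Re D\in\Lambda^\circ$ all the sums and integrals concerned converge absolutely.

By \eqref{eis}, a block $\{j\}$ is $O(y^{\eta/2})$ after multiplication by $s_j-2=D.F_j$. A larger block is holomorphic and $O(y^{-1+\eta})$. Multiply by $\prod_j(D.F_j)$ and expand the products using \eqref{eis}. All the resulting terms are $O(y^{3\eta})$, and so have holomorphic integrals throughout the tube, apart from one term for each $i$.

In the exceptional term $v_i=(1,0)$, the other blocks are singletons, and each of them contributes its main term. The power of $y$ that occurs is
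$$
y^{s_i/2+\sum_{j\ne i}(1-s_j/2)}=y^{1-D.h_i}.
$$
Its integral against $y^{-2}\dd y$ over $y\ge1$ is $1/(D.h_i)$, and the rest of the fundamental domain is compact. This proves the lemma.
\end{proof}

\subsection{Summation over $q$}

Let $G^{(j)}=\sum_{2^j\le q<2^{j+1}}\mu(q)G_q$. Suppose that all $|\Re m_i|\le\ve$, where $\ve<\eta/10$, and consider $G^{(j)}(D+zA)$ on the strip $-\eta/4\le\Re z\le4\ve$.

Apart from a fixed power of $1+|\mathbf s|+|z|$, Lemma \ref{cont} bounds this function by $O(2^{(C+1)j})$ throughout the strip. On the right-hand edge, the multidegree of $D+zA$ has real parts in $[7\ve,9\ve]$. This defines a compact subset of $\Lambda^\circ$, and so Lemma \ref{decay} improves the bound there to $O_\ve(2^{-j/2})$. The Phragm\'en--Lindel\"of principle now gives
$$
G^{(j)}(D)\ll_\ve(1+|\mathbf s|)^{C'}2^{j((C+1)\vartheta-(1-\vartheta)/2)},\qquad\vartheta=\frac{16\ve}{16\ve+\eta}.
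$$

The exponent is negative when $\ve$ is small. By \eqref{mob}, the function $G=c_0\sum_jG^{(j)}$ is then holomorphic and of polynomial growth on the tube $|\Re m_i|<\ve$. Since $F_i.F_j=1$ for $i\ne j$, Hypothesis M is established.

In particular $Z_{U,H}(s)$ continues to $\Re s>1-\ve/2$, with polynomial growth and with no pole other than $s=1$. The Tauberian theorem in \cite[Appendix A]{ct0} gives \eqref{manin}, and Theorem \ref{main} identifies $P$. This completes the proof of Theorem \ref{quintic}.

\section{Compactifications of the additive plane}

In this section we prove the general assertions of Theorem \ref{additive}. Let $D_\alpha$ be the boundary components over $\Q$, with canonical sections $s_\alpha$. Let $\zeta_\alpha$ be the Dedekind zeta function of the field of constants of $D_\alpha$, and write $-K_X=\sum\kappa_\alpha D_\alpha$.

Suppose that a non-zero linear form $t$ has no pole along $D_\alpha$. Translations preserve each geometric component of $D_\alpha$ and change $t$ by arbitrary constants. Hence $t$ is non-constant on each such component. A general line on which $t$ is constant has just one point at infinity, and this point must move along $D_\alpha$. It follows that $t$ defines a morphism $X\to\PP^1$, that $D_\alpha$ is a section, and that $t$ has a pole along every other boundary component. By adjunction $\kappa_\alpha=2$.

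Two independent linear forms cannot both be regular along a boundary component. There are therefore only finitely many special forms, up to scalars.

Let $\psi=\prod\psi_v$ be the standard character of $\A/\Q$. For $a\in\Q^2$ put
$$
\hat H_v(\mathbf z;a)=\int_{\Q_v^2}H_v(x)^{-1}\prod_\alpha\|s_\alpha(x)\|_v^{z_\alpha}\,\psi_v(a\cdot x)\dd x.
$$
We choose the metrics so that $H_v=\prod\|s_\alpha\|_v^{-\kappa_\alpha}$. The transform $\hat H(s;a)$ of $H^{-s}$ then corresponds to $z_\alpha=\kappa_\alpha(s-1)$. Let $\mathcal A(a)$ be the set of $\alpha$ such that $a\cdot x$ has no pole along $D_\alpha$. The following is contained in \cite[\S\S7--10]{ct}.

\begin{lem}[Chambert-Loir and Tschinkel]\label{clt}
The product $\prod_p\hat H_p(\mathbf z;a)$ vanishes unless $a$ lies in a certain lattice. There exist $\eta,C>0$ such that
$$
\prod_p\hat H_p(\mathbf z;a)=\varphi(\mathbf z;a)\prod_{\alpha\in\mathcal A(a)}\zeta_\alpha(1+z_\alpha),
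$$
where $\varphi$ is holomorphic and $O((1+|a|)^C)$ for $\Re z_\alpha>-\eta$. If $a=na_0$ with $a_0\neq0$ fixed, then the Euler factor of $\varphi$ at $p$ is uniformly $1+O(p^{-1-\eta})$, for all large $p$ at which $n$ is a unit.
\end{lem}

\subsection{The sum over conics}

Fix a special form $t$. For $0\le\tau\le1$ put $g_\tau(t)=c(t)\langle t\rangle^{-\tau}$. For $n\in\Q^\times$ let $\hat g_\tau(n)$ be the product of the Fourier transforms of the local factors of $g_\tau$. It is supported on a lattice in $\Q$.

Lemma \ref{clt} applies to the finite factors, with $z_\alpha$ equal to $\tau$ times the order of the pole of $t$ along $D_\alpha$. At the primes dividing $n$ we use the trivial bound $\int H_p^{-1}=1+O(1/p)$. It follows that the product of the finite factors is continuous in $\tau$, and is uniformly $O(|n|^{1/4})$.

Invariant vector fields on $U$ extend to $X$ and preserve $\partial_1\wedge\partial_2$. Hence $\log H_\infty$ is Lipschitz on $\R^2$. The real factor $g_{\tau,\infty}$ therefore satisfies $|g_{\tau,\infty}'|\ll g_{\tau,\infty}$, and its integral is bounded. Its periodisation is thus uniformly Lipschitz, and Parseval's identity gives $\sum_nn^2|\hat g_{\tau,\infty}(n)|^2\ll1$. By Cauchy's inequality,
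\begin{equation}\label{tail}
\sum_{|n|>R}|\hat g_\tau(n)|\ll R^{-1/4}.
\end{equation}
This is uniform in $\tau$. It is also uniform over real metrics in a bounded Lipschitz family.

For $\tau>0$ the function $g_\tau$ is integrable on $\A$. Indeed, for almost all $p$ its local factor equals $1-p^{-2}$ on $\Z_p$, and has integral $O(p^{-1-\tau})$ over the complement. It is continuous, and it changes by a bounded factor under translation by a compact set. Its periodisation over $\Q$ is therefore continuous. By \eqref{tail} we may apply Poisson summation, and the expression inside the limit \eqref{gamma} becomes $\sum_{n\ne0}\hat g_\tau(n)$. The limit thus exists, and
\begin{equation}\label{gamma2}
\gamma=\sum_{n\ne0}\hat g_0(n).
\end{equation}

\subsection{The height zeta function}

Write $H_\infty=H_\infty^0e^{\lambda}$, where $H^0_\infty$ comes from a fixed smooth metric. Suppose first that $\lambda$ is smooth on $X(\R)$ and that $\lambda\ll1$. Integration by parts along invariant vector fields gives
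$$
\hat H_\infty(s;a)\ll_N\big((1+|s|)(1+\|\lambda\|_{C^N})\big)^N(1+|a|)^{-N}
$$
in a fixed vertical strip about $\Re s=1$. By Lemma \ref{clt}, the Poisson formula $Z_{U,H}(s)=\sum_a\hat H(s;a)$ then continues $Z_{U,H}$ to such a strip.

The term $a=0$ is $V(s)$. If $a\cdot x=nt$, with $t$ special and $n\ne0$, then the term contains the single factor $\zeta(2s-1)$. By Fubini's theorem at each place, its residue at $s=1$ is $\hat g_0(n)$. The other terms are holomorphic. In view of \eqref{gamma2}, the polynomial \eqref{defP} is the one stated in Theorem \ref{additive}. Call it $P_\lambda$. The error term in the Tauberian theorem depends linearly on the bound for the zeta function, and so
\begin{equation}\label{smooth}
N_{U,H}(B)=BP_\lambda(\log B)+O\big((1+\|\lambda\|_{C^N})^NB^{1-\delta_0}\big)
\end{equation}
for certain fixed $N$ and $\delta_0>0$.

Now let $\lambda$ be Lipschitz, and define $P_\lambda$ by the formula in Theorem \ref{additive}. Choose smooth functions $\lambda_\ve$ with bounded Lipschitz constants, such that $|\lambda-\lambda_\ve|\le\ve$ and $\|\lambda_\ve\|_{C^N}\ll\ve^{-N}$. Replacing $\lambda$ by $\lambda_\ve$ changes the polar coefficients of $V$ by $O(\ve)$. By \eqref{tail} and \eqref{gamma2}, it changes each $\gamma$ by $O(\ve R^{5/4}+R^{-1/4})$, for any $R\ge1$. Taking $R=\ve^{-2/3}$, we see that $P_\lambda-P_{\lambda_\ve}$ has coefficients $O(\ve^{1/6})$.

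The counting function for $\lambda$ at $B$ lies between those for $\lambda_\ve$ at $Be^{-\ve}$ and $Be^{\ve}$. We apply \eqref{smooth} to the latter, and take $\ve$ to be a small negative power of $B$. This gives \eqref{manin} with $P=P_\lambda$.

\section{Identification of the constant $\beta$}

It remains to treat the surface \eqref{D5}. The complement of its line is parametrised by $(1,t^2,t,y,t^3-y^2)$. Translations in $(t,y)$ act linearly on these coordinates, and
$$
H_v=\max\{1,|t|_v^2,|y|_v,|t^3-y^2|_v\}.
$$
By \cite[\S2]{bb}, the boundary of the minimal desingularisation is a tree. Its central component has $\kappa_\alpha=6$, and its three arms have coefficients $(3)$, $(4,2)$ and $(5,4)$. Only one coefficient equals $2$, and the curves on which $t$ is constant are conics. Thus $t$ is the only special form.

Theorem 1 of \cite{bb} states that
$$
Z_{U,H}(s)=E_1(s)E_2(s)G_1(s)+\frac{12/\pi^2+2\beta}{s-1}+G_2(s),
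$$
with $G_2$ holomorphic at $s=1$. It therefore suffices to check that $E_1E_2G_1=V$. In the notation of \cite[\S6]{bb}, the left-hand side is $G_{1,1}(s)\prod_pF_p(s-5/6)$.

For $T\ge1$, the substitution $t=T^{1/3}u$, $y=T^{1/2}u'$ shows that the region $H_\infty\le T$ has area $2T^{5/6}g(T^{-1/6})$, where $g$ is the function defined in \cite[\S5.2]{bb}. Hence
$$
\int_{\R^2}H_\infty^{-s}\dd t\dd y=12s\int_0^1v^{6s-6}g(v)\dd v=G_{1,1}(s).
$$

At a prime $p$, put $z=s-1$, $q=1-1/p$ and $a_k=(p^{1+kz}-1)^{-1}$. The desingularisation and its boundary have good reduction at every prime. Integrating over residue classes, we obtain
\begin{align*}
\int_{\Q_p^2}H_p^{-s}\dd t\dd y={}&1+q(a_2+a_4)+q\big(a_3+(1-2/p)a_6+qa_3a_6\big)\\
&+q^2a_4(1+a_2+a_6)+q^2a_5(1+a_4+a_6).
\end{align*}
Clearing denominators verifies the identities
\begin{align*}
a_3+(1-2/p)a_6+qa_3a_6&=(q+p^{3z})a_6,\\
a_4(1+a_2+a_6)&=(1+p^{1+4z})a_2a_6,\\
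a_5(1+a_4+a_6)&=(1+p^{1+5z})a_4a_6.
\end{align*}
They transform the integral into the expression for $F_p(z+1/6)$ displayed in \cite[\S6]{bb}. Thus $E_1E_2G_1=V$, and comparing residues at $s=1$ gives $12/\pi^2+2\beta=\gamma$. This completes the proof of Theorem \ref{additive}.

\end{document}
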